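\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\ve}{\varepsilon}
\newcommand{\bd}{\partial}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Systolic pairings of periodic Reeb orbits]
{Systolic pairings of periodic Reeb orbits in homology 3-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider an arbitrary contact form on an integral homology $3$-sphere
and prove that the systolic pairings of one periodic Reeb orbit with the
other ones are dense in an interval, which contains the pairing of that
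orbit with itself. It follows that the systolic interval has no gaps and
coincides with the enlarged systolic interval of Hutchings. This answers
two questions of Bechara Senior, Hryniewicz and Salom\~ao.
\end{abstract}

\maketitle

\section{Introduction}

A contact form $\lambda$ on a closed $3$-manifold $M$ determines the Reeb
vector field $R$ by the equations $d\lambda(R,\cdot)=0$ and $\lambda(R)=1$.
Throughout, $M$ is an integral homology sphere oriented by
$\lambda\wedge d\lambda$, and $V=\int_M\lambda\wedge d\lambda$.
Let $\cO$ be the set of simple periodic orbits of $R$, and let $T(\gamma)$
be the period of $\gamma\in\cO$. D.~Bechara Senior, U.~Hryniewicz and
P.~Salom\~ao introduced in~\cite{bhs} the {\it systolic pairing}
\[
   \rho(\gamma,\gamma')=\frac{\lk(\gamma,\gamma')\,V}{T(\gamma)\,T(\gamma')}
\]
of two distinct orbits, and the {\it systolic interval} $I(\lambda)$, which
is the smallest closed interval containing all these numbers.
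Following a suggestion of M.~Hutchings, one may also allow $\gamma=\gamma'$,
by defining $\lk(\gamma,\gamma)$ to be the rotation number of the linearized
flow along $\gamma$ in the Seifert framing. The interval obtained in this
way is called the {\it enlarged systolic interval}.

It is asked in~\cite[Question~3]{bhs}, for $M=S^3$, whether the pairings are
dense in $I(\lambda)$. It is also asked in~\cite[\S1.1]{bhs} whether the two
intervals always coincide, and this is checked there for toric domains.
The same paper shows that the pairings with a fixed orbit have infimum at
most $1$ and supremum at least $1$ if the Liouville measure is approximated
by periodic orbits, a condition which is generic by~\cite{irie2}.
These inequalities are versions of the mean action theorem of
Hutchings~\cite{h1}; see also~\cite{bp}. They concern extreme values, whereas
the first question asks for individual orbits with intermediate values.
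Related results on intermediate values concern more special situations, such
as Hopf links in the tight $3$-sphere~\cite{hms}, maps of the
disk~\cite{disk}, and linking ratios on star-shaped
hypersurfaces~\cite{star}.

Our main result needs no tightness, convexity or non-degeneracy assumption.

\begin{thm}\label{thm01}
For every $\gamma\in\cO$, the closure of the set
$\{\rho(\gamma,\gamma')\mid \gamma'\in\cO,\ \gamma'\ne\gamma\}$ is a compact
interval which contains both $\rho(\gamma,\gamma)$ and $1$.
\end{thm}

The interval may be a single point, as it is for an ellipsoid.
The first two parts of the next statement answer the questions above, and
the third answers~\cite[Question~1]{bhs}.

\begin{cor}\label{cor02}
The following hold for every contact form $\lambda$ on $M$.
\begin{itemize}
\item[(1)] The pairings of distinct periodic orbits are dense in $I(\lambda)$.
\item[(2)] The enlarged systolic interval equals $I(\lambda)$.
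\item[(3)] $I(\lambda)$ is a point if and only if either $\cO$ has exactly
two elements or every orbit of $R$ is periodic.
\end{itemize}
\end{cor}

The proof has two steps. We first replace the period by the linking number
with a weighted link of periodic orbits, with an error which is uniform over
all of $\cO$. The problem then becomes one about homology classes in a link
exterior. We cut this exterior along tori and join the classes of any two
orbits through the resulting pieces.

Several ingredients have predecessors. The linking form on invariant
measures and its continuity were stated by \'E.~Ghys~\cite{ghys}; we prove
the version that we use. Differentiating the Weyl law of~\cite{cghr} is an
idea of K.~Irie~\cite{irie2}. The construction of Birkhoff sections from
weighted links which link all invariant measures positively appears
in~\cite{cdhr}, for generic forms; see also~\cite{cm}, and~\cite{hs} for
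dynamically convex forms. The Nielsen-Thurston decomposition was combined
with the Poincar\'e-Birkhoff theorem in annular covers by
P.~Le Calvez~\cite{lc}.

Section~2 fixes the notation, states the results quoted from contact
geometry, and constructs the linking form. Two preparatory sections follow.
Periods are approximated by linking numbers in Section~3, and a
cross-section in the exterior of a link of periodic orbits is found in
Section~4. In Section~5 we show that any two periodic orbits are joined by
arbitrarily fine chains of periodic orbits, and we deduce
Theorem~\ref{thm01} and Corollary~\ref{cor02}.

\section{Preliminaries}

All forms and vector fields are smooth, and all measures are Borel measures.
We write $\phi_t$ for the flow of $R$. The set $\cO$ has at least two
elements by~\cite{cgh}.

\subsection{Invariant measures and link exteriors}

We identify $\gamma\in\cO$ with the invariant measure of mass $T(\gamma)$
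carried by it. A {\it cycle} is a finite real linear combination of elements
of $\cO$. We extend $T$ linearly and $\lk$ bilinearly to cycles.
Let $\cP$ be the compact convex set of invariant probability measures, with
the weak topology, and let $\cK\subset\cP$ be the closed convex hull of the
measures $\gamma/T(\gamma)$.

For a finite set $L\subset\cO$, let $M_L$ be the compact manifold obtained
by replacing each orbit in $L$ by its torus of normal directions. The flow
lifts smoothly to $M_L$, and on the boundary it is the linearized flow.
On the torus over $\gamma$, all invariant probability measures have the same
asymptotic cycle, namely
$(\mathfrak l+\lk(\gamma,\gamma)\mathfrak m)/T(\gamma)$, where $\mathfrak m$
is the meridian and $\mathfrak l$ is the Seifert longitude.

For $\gamma\in L$, let $\eta_\gamma$ be a closed $1$-form on $M_L$ whose
periods are the linking numbers with $\gamma$. A finite invariant measure
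$\mu$ on $M$ has an invariant lift $\tilde\mu$ to $M_L$, and we set
\[
   \ell_\gamma(\mu)=\int\eta_\gamma(R)\,d\tilde\mu .
\]
By the preceding remark this depends on none of the choices. It is
continuous in $\mu$, since a limit of lifts is a lift of the limit. We have
$\ell_\gamma(\gamma')=\lk(\gamma,\gamma')$ for all $\gamma'\in\cO$,
including $\gamma'=\gamma$. We define $\ell_\xi$ for a cycle $\xi$ by
linearity.

We will use the criterion of Schwartzman and Fried~\cite{sch,fried}: if a
class in $H^1(M_L;\R)$ is positive on the asymptotic cycles of all invariant
probability measures, then $M_L$ fibers over the circle with connected
fibers transverse to the flow. Such a fiber is called a {\it cross-section}.

\subsection{Spectral invariants and holomorphic curves}

Hutchings defined in~\cite{h2} positive real numbers $c_k(\alpha)$, $k\ge1$,
for every contact form $\alpha$ on $M$. They have the following properties.
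\begin{itemize}
\item[(S1)] They are invariant under diffeomorphisms, and
$(\min f)\,c_k(\alpha)\le c_k(f\alpha)\le(\max f)\,c_k(\alpha)$ for every
positive function $f$.
\item[(S2)] $c_k(\alpha)$ is a finite sum of periods of Reeb orbits of
$\alpha$, with repetitions allowed.
\item[(S3)] $\lim_{k\to\infty}c_k(\alpha)^2/k=2\vol(\alpha)$, where
$\vol(\alpha)=\int_M\alpha\wedge d\alpha$.
\item[(S4)] Let $\alpha$ be non-degenerate and let $J$ be an
$\alpha$-compatible almost complex structure on $\R\times M$. Through each
point there is a non-constant connected $J$-holomorphic curve, asymptotic to
Reeb orbits, whose positive ends have total period at most $c_1(\alpha)+1$.
\end{itemize}
The last property is immediate from the max-min definition of $c_1$.
The set of all the sums in (S2) has Lebesgue measure zero by~\cite{irie1}.

Let $\alpha_v$, $v\in[0,1]$, be a path of contact forms with Reeb fields
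$R_v$. The isotopy in Gray's theorem pulls $\alpha_v$ back to
$e^{g_v}\alpha_0$, with $\max|\bd_vg_v|=\max|(\bd_v\alpha_v)(R_v)|$.
So (S1) gives
\begin{equation}\label{eqgray}
   |\log c_k(\alpha_1)-\log c_k(\alpha_0)|
   \le\int_0^1\max_M|(\bd_v\alpha_v)(R_v)|\,dv .
\end{equation}

Let $C$ be a curve as in (S4) whose image is not a cylinder over a periodic
orbit, and let $a^+$ and $a^-$ be the cycles formed by its positive and
negative ends. For every simple periodic orbit $\delta$ of $\alpha$,
\begin{equation}\label{eqint}
   \lk(a^+-a^-,\delta)\ge\#\big(C\cap(\R\times\delta)\big).
\end{equation}
Indeed, all intersections are positive, and their algebraic number is the
difference of the linking numbers of $\delta$ with a high and a low slice of
$C$. By~\cite{hwz}, a positive end at the $m$-fold cover of $\delta$ winds
around $\delta$ at most $m\lk(\delta,\delta)$ times, and a negative end winds
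at least that many times. Compare the knot filtration in~\cite{h1}.

\subsection{The linking form}

In this subsection $R$ can be any nowhere vanishing vector field on $M$.

\begin{lemma}\label{lemmaQ}
One can associate with each such $R$ a bilinear function $Q_R$ of pairs of
finite invariant measures in such a way that the following hold.
\begin{itemize}
\item[(1)] $Q_R(\gamma,\mu)=\ell_\gamma(\mu)$ for every periodic orbit
$\gamma$ and every $\mu$.
\item[(2)] Let $R_n\to R$ uniformly on $M$ and in $C^\infty_{\rm loc}$ on an
open set $U$. Let $a_n\to a$ and $b_n\to b$ weakly, where $a_n$ and $b_n$ are
$R_n$-invariant and all $a_n$ are supported in one compact subset of $U$.
Then $Q_{R_n}(a_n,b_n)\to Q_R(a,b)$.
\end{itemize}
In particular, $Q=Q_R$ is continuous on $\cP\times\cP$.
\end{lemma}

\begin{proof}
Let $X$ be obtained from $M\times M$ by replacing the diagonal by its sphere
bundle of normal directions, and let $\Omega$ be a volume form on $M$ of
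total volume $1$. Since $M$ is a homology sphere,
$\pi_1^*\Omega-\pi_2^*\Omega$ is dual to the diagonal up to sign, so it has
a smooth primitive $\omega$ on $X$. By Stokes' theorem, after fixing the
sign of $\omega$ we have $\int_{c\times c'}\omega=\lk(c,c')$ for disjoint
loops $c$ and $c'$; see~\cite{bc}. The restriction of $\omega$ to $\bd X$ is
closed. For $p\ne q$ set
\[
   K(p,q)=\omega\big((R_p,0),(0,R_q)\big).
\]
The vector field $(R,R)$ is tangent to the diagonal and lifts smoothly to
$X$. Let $\sigma$ be the contraction of $\omega$ with this lift. It is a
smooth $1$-form on $X$, and $K(p,q)=\sigma(0,R_q)$.

Choose a smooth family of small open disks $D_p$ centered at $p\in M$ and
transverse to $R$, and a small $r>0$, so that the sets $\phi_{(-r,r)}(D_p)$
are flow boxes. Let $\kappa$ be a smooth function on $M\times M$ which
equals $1$ near the diagonal and is such that $\kappa(p,\cdot)$ has compact
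support in the box at $p$. Put $E=\{(p,q)\mid q\in D_p\}$, and let $\hat E$
be obtained by replacing $\{q=p\}$ by its circle bundle of normal
directions. For $(p,q)\in E$ with $q\ne p$, define
\[
   G(p,q)=\int_{-r}^r(\kappa K)(p,\phi_s(q))\,ds .
\]
This is the integral of $\kappa\sigma$ over an arc in the fiber of $X$ over
$p$, which is $M$ blown up at $p$. In flow box coordinates the arc is the
lift of a straight segment, so its length is uniformly bounded. When $q$
tends to $p$ from a direction $w$, the arc converges to the lifted orbit
segment through $p$ together with the half circle of directions from $-R_p$
through $w$ to $R_p$. Hence $G$ extends to a compactly supported continuous
function on $\hat E$, with
\[
   G(p,w)=\int_{-r}^r(\kappa K)(p,\phi_s(p))\,ds+g(p,w),
\]
where $g(p,w)$ is the integral of $\sigma$ over that half circle. The length
bound also shows that $K$ is integrable for every product of invariant
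measures.

Let $\gamma$ be a periodic orbit. Integrating $\omega$ along the half circles
gives a $1$-form $\zeta$ on the torus of normal directions of $\gamma$. It is
closed, because $\omega|_{\bd X}$ is closed and the endpoints of the half
circles sweep out only two curves. The linearized flow permutes the half
circles, so with the appropriate sign convention the value of $\zeta$ on the
lifted vector field is $g$. Let $w$ be a framing of $\gamma$, regarded as a
loop on the torus, and let $\gamma_w$ be the push-off. Letting $\gamma_w$
approach $\gamma$ gives
\[
   \lk(\gamma,\gamma_w)=\iint_{\gamma\times\gamma}K+\int_w\zeta .
\]
Both sides are affine in the homology class of $w$. Therefore the integral
of $g$ against any invariant lift of the measure $\gamma$ is the number
\[
   e_\gamma=\lk(\gamma,\gamma)-\iint_{\gamma\times\gamma}K .
\]

In a flow box, an invariant measure $b$ is the product of $ds$ and a
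transverse measure. Write $b_p$ for this measure on $D_p$, and let
$m=\int b_p\,da(p)$, a measure on $E$. There is a local flow on $E$ which
moves $p$ by $\phi_t$ and $q$ by holonomy. It preserves $m$ and lifts to
$\hat E$, and on $\bd\hat E$ it is the linearized flow. Atoms of $b_p$ lie on
periodic orbits, since $b$ is finite. So the part of $m$ on $\{q=p\}$ is
$\sum_\gamma a_\gamma b_\gamma\,\gamma$, where
$a_\gamma=a(\gamma)/T(\gamma)$ and $b_\gamma=b(\gamma)/T(\gamma)$.
It follows that for every invariant lift $\hat m$ of $m$ to $\hat E$,
\begin{equation}\label{eqQ}
   \iint(1-\kappa)K\,da\,db+\int G\,d\hat m
   =\iint K\,da\,db+\sum_\gamma a_\gamma b_\gamma e_\gamma .
\end{equation}
We define $Q_R(a,b)$ to be this number. The right-hand side shows that it
does not depend on the boxes, on $\kappa$ or on $\hat m$.

For (2), take the boxes so small that those centered on the supports of the
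$a_n$ stay in a compact subset of $U$, and use the same disks and the same
$\kappa$ for all large $n$. Then $(1-\kappa)K_n\to(1-\kappa)K$ uniformly, and
$G_n\to G$ uniformly over those supports. The measures $m_n$ converge to $m$
on compactly supported functions, and every limit of invariant lifts
$\hat m_n$ is an invariant lift of $m$. So the left-hand side
of~\eqref{eqQ} converges.

Assertion (1) holds for $\mu=\gamma$ by the choice of $e_\gamma$, so we may
assume that $\mu(\gamma)=0$. Integrating $\omega$ over $\gamma$ in the first
variable gives a $1$-form $\beta$ on $M\setminus\gamma$ with
$Q_R(\gamma,\mu)=\int\beta(R)\,d\mu$. Its integral over each loop is the
linking number with $\gamma$, so $\beta-\eta_\gamma=df$ for a function $f$
on $M\setminus\gamma$. The function $df(R)$ is $\mu$-integrable, and its time
averages vanish almost everywhere by Poincar\'e recurrence. By the ergodic
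theorem its integral is zero.
\end{proof}

\section{Periods as linking numbers}

\begin{prop}\label{propapprox}
There is a measure $\nu\in\cK$ such that $\ell_\gamma(\nu)=T(\gamma)/V$ for
all $\gamma\in\cO$. Moreover, for each $\ve>0$ there is a cycle $\xi$ such
that
\begin{equation}\label{eqapprox}
   |\lk(\xi,\gamma)-T(\gamma)|\le\ve\,T(\gamma)
   \quad\text{for all }\gamma\in\cO .
\end{equation}
\end{prop}

The cycle $\xi$ has to consist of orbits of $\lambda$ itself, so a generic
perturbation of $\lambda$ is of no use here. We will instead change the
periods by a definite amount, while changing the orbits only in arbitrarily
thin solid tori.

\begin{lemma}\label{lemmaweyl}
Let $\xi=\sum_{i=1}^n x_i\gamma_i$ be a cycle and let $c\in\R$. If
$\lk(\xi,\gamma)\ge c\,T(\gamma)$ for all $\gamma\in\cO$, then
$T(\xi)\ge cV$.
\end{lemma}

\begin{proof}
Put $\tau_i=\lk(\gamma_i,\gamma_i)$. Choose disjoint tubular neighborhoods
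$N_i$ of the $\gamma_i$, with coordinates $t\in\R/\Z$ and
$z=\varrho e^{\sqrt{-1}\theta}$ inducing the Seifert framing. By Darboux's
theorem with parameters we may assume that
\[
   d\lambda=\varrho\,d\varrho\wedge d\theta+dH_i\wedge dt,
   \qquad H_i=O(\varrho^2).
\]
The linearized return map is conjugate either to a rotation or, up to sign,
to a triangular matrix with positive eigenvalues. So after a contractible
loop of linear symplectic coordinate changes we have
\[
   H_i=H_i^0+\varrho^2h_i(\vartheta)+O(\varrho^3),\qquad
   H_i^0=-\pi\tau_i\varrho^2,\qquad \vartheta=\theta-2\pi\tau_it .
\]
Here either $h_i=0$, or else $2\tau_i\in\Z$ and $h_i$ is $\pi$-periodic with
$h_i(0)=0$. Take closed forms $\eta_i$ on $M\setminus\gamma_i$ which
represent linking with $\gamma_i$, with $\eta_i=d\theta/2\pi$ on $N_i$ and
$\eta_i=\lk(\gamma_i,\gamma_j)\,dt$ on $N_j$ for $j\ne i$. The constants
denoted by $C$ below depend only on these data and on $\xi$ and $c$.

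We first make the flow a rigid rotation near each $\gamma_i$. Fix a smooth
non-decreasing function $\chi$ which is $0$ on $[0,1/2]$ and $1$ on
$[1,\infty)$. For small $r>0$, set $\lambda_r=\lambda$ outside the $N_i$ and
\[
   \lambda_r=\lambda-\big(1-\chi(\varrho/2r)\big)(H_i-H_i^0)\,dt
   \quad\text{on }N_i .
\]
As $r\to0$, the forms $\lambda_r$ and $d\lambda_r$ converge uniformly to
$\lambda$ and $d\lambda$. So $\lambda_r$ is a contact form; let $R_r$ be its
Reeb field. Hamilton's equations in $N_i$ give, uniformly in $r$,
\begin{equation}\label{eqode}
   \Big|\frac{d\varrho}{dt}\Big|\le C\varrho,\qquad
   \Big|\frac{d\vartheta}{dt}\Big|\le C\big(|h_i(\vartheta)|+\varrho\big).
\end{equation}
Both $\varrho$ and $\vartheta$ are constant along orbits in
$\{\varrho\le r\}$.

Next, let $\beta_{i,r}$ be the smooth $1$-form on $M$ which equals $\eta_i$
outside $N_i$ and is given on $N_i$ by
\[
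   \beta_{i,r}=\tau_i\,dt+\chi(\varrho/r)\,\frac{d\vartheta}{2\pi}.
\]
On $\{\varrho\le r\}$ we have
$d\lambda_r=\varrho\,d\varrho\wedge d\vartheta$, so $d\beta_{i,r}$ is a
non-negative multiple of $d\lambda_r$. Also $|\beta_{i,r}(R_r)|\le C$
by~\eqref{eqode}. Hence there is $s_0>0$, independent of $r$, such that for
$s\in[0,s_0]^n$ the form
\[
   \lambda_{r,s}=\lambda_r+\sum_i s_i\beta_{i,r}
\]
is a contact form whose Reeb field is a positive multiple of $R_r$.
The form $d\beta_{i,r}$ has integral $1$ over a meridian disk, so Stokes'
theorem gives
\begin{equation}\label{eqvol}
   \Big|\vol(\lambda_{r,s})-V-2\sum_i s_iT(\gamma_i)\Big|\le C(|s|^2+r).
\end{equation}

The essential point is the following estimate, which is uniform in $k$:
\begin{equation}\label{equnif}
   |\log c_k(\lambda_{r,s})-\log c_k(\lambda_{r',s})|\le Cr^2
   \quad\text{for }0<r'\le r .
\end{equation}
To prove it, we pass from one form to the other along two segments.
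On the first we keep $\lambda_r$ and change $\beta_{i,r}$ linearly to
$\beta_{i,r'}$. All Reeb fields on this segment are multiples of $R_r$, and
$(\beta_{i,r}-\beta_{i,r'})(R_r)=0$. So $c_k$ is constant by~\eqref{eqgray}.
On the second we change $\lambda_r$ linearly to $\lambda_{r'}$. The
intermediate flows satisfy~\eqref{eqode} and are the same rotation on
$\{\varrho\le r'\}$. Thus we again have contact forms, with uniformly
bounded Reeb fields. Since $\lambda_r-\lambda_{r'}=O(r^2)\,dt$,
inequality~\eqref{eqgray} yields~\eqref{equnif}.

Fix a small $u>0$, and consider the path
\[
   s_i(v)=u\big(\max(-x_i,0)+v\,x_i\big),\qquad v\in[0,1].
\]
Fix also $r$ and $k$. By~\eqref{equnif}, the functions
$f(v)=c_k(\lambda_{r',s(v)})$ are bounded independently of $r'\le r$. So the
orbits provided by (S2) have $R_{r'}$-period at most some number $\Lambda$
independent of $r'$. We claim that, if $r'$ is small enough, every closed
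orbit $\delta$ of $R_{r'}$ with period at most $\Lambda$ satisfies
\begin{equation}\label{eqslope}
   \sum_i x_i\int_\delta\beta_{i,r'}\ge(c-u)\int_\delta\lambda_{r'} .
\end{equation}
If $\delta$ misses all the sets $\{\varrho\le2r'\}$, then it is an orbit of
$R$, and~\eqref{eqslope} follows from the hypothesis. Otherwise,
by~\eqref{eqode}, it stays in a region $\varrho=O(r')$ of some $N_j$, and it
goes around $N_j$ a bounded number $d$ of times. Here the constants depend
on $\Lambda$. If $h_j=0$, then the change of $\vartheta$ along $\delta$ is
$O(r')$. If $h_j\ne0$, then this change is a multiple of $\pi$, and it must
vanish: once $\vartheta$ takes a value in $\pi\Z$, Gronwall's inequality
and~\eqref{eqode} keep it within $O(r')$ of that value for a whole period.
The set $\{\varrho\le r'\}$ is invariant, and $\beta_{j,r'}$ agrees with
$\tau_j\,dt$ along the orbits in it. Thus in all cases
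\[
   \int_\delta\beta_{i,r'}=d\lk(\gamma_i,\gamma_j)+O(r'),\qquad
   \int_\delta\lambda_{r'}=d\,T(\gamma_j)+O(r').
\]
The hypothesis for $\gamma=\gamma_j$ now gives~\eqref{eqslope}.

Take such an $r'$. The function $f$ is Lipschitz by~\eqref{eqgray}.
By (S2), for each $v$ there is a finite sum $\delta_v$ of closed orbits of
$R_{r'}$ such that
\[
   f(v)=\int_{\delta_v}\lambda_{r',s(0)}+v\,u\,B_v,\qquad
   B_v=\sum_i x_i\int_{\delta_v}\beta_{i,r'} .
\]
The first term lies in a fixed set of measure zero. The numbers $B_v$ lie in
a countable set, because the integral of $\beta_{i,r'}$ over a closed orbit
belongs to $\Z\cup\tau_i\Z$. The derivative of a Lipschitz function vanishes
almost everywhere on the preimage of a null set. Applying this to
$f(v)-vuB$ for each possible value $B$, we find that $f'(v)=uB_v$ for almost
every $v$. The integral of $\lambda_{r'}$ over $\delta_v$ differs from $f(v)$
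by at most $Cuf(v)$. So~\eqref{eqslope} gives $(\log f)'\ge u(c-Cu)$ almost
everywhere. Integrating and using~\eqref{equnif}, we obtain
\[
   \log c_k(\lambda_{r,s(1)})-\log c_k(\lambda_{r,s(0)})\ge u(c-Cu)-Cr^2 .
\]
This inequality no longer involves $r'$. Let $k\to\infty$ using (S3), and
then let $r\to0$ using~\eqref{eqvol}. The result is
$u\,T(\xi)/V\ge uc-Cu^2$. Since $u>0$ can be arbitrarily small, the lemma
follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propapprox}]
Let $\gamma_1,\dots,\gamma_n\in\cO$. The image of $\cK$ under
$(\ell_{\gamma_1},\dots,\ell_{\gamma_n})$ is a compact convex subset of
$\R^n$. By Lemma~\ref{lemmaweyl}, every closed half-space containing this
image contains the point $(T(\gamma_i)/V)_i$. So that point lies in the
image. Since $\cK$ is compact, there is one $\nu\in\cK$ which works for all
$\gamma\in\cO$.

Let $\nu_j\to\nu$ be convex combinations of normalized periodic orbits.
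Since $\lk$ is symmetric,
\[
   Q(\nu,\gamma)=\lim_j\lk(\nu_j,\gamma)=\ell_\gamma(\nu)=T(\gamma)/V .
\]
By Lemma~\ref{lemmaQ}, $Q(\nu_j,\cdot)$ converges to $Q(\nu,\cdot)$
uniformly on $\cP$. Hence $\xi=V\nu_j$ satisfies~\eqref{eqapprox} for
large $j$.
\end{proof}

\section{Cross-sections in the exterior of periodic orbits}

\begin{prop}\label{propsection}
There is a finite set $L_0\subset\cO$ such that the flow on $M_L$ has a
cross-section for every finite $L$ with $L_0\subset L\subset\cO$.
\end{prop}

We will show that each invariant measure links some periodic orbit
non-trivially. Two lemmas are needed for this.
Put $\Lambda=c_1(\lambda)+2$, and let $x$ be a non-periodic point. Choose an
open disk $D$ through $x$, transverse to $R$, so small that the closure of
$W=\phi_{(-\Lambda,\Lambda)}(D)$ lies in an embedded flow box. Fix a
$\lambda$-compatible almost complex structure $J$. For $z\in D$, the surface
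$P_z=\R\times\phi_{(-\Lambda,\Lambda)}(z)$ is $J$-holomorphic.

\begin{lemma}\label{lemmalocal}
There is a neighborhood $D'$ of $x$ in $D$ with the following property.
Let $(\alpha,J')$ be a non-degenerate contact form and a compatible almost
complex structure which agree with $(\lambda,J)$ over $W$. Let $C$ be a
$J'$-holomorphic curve through $(0,x)$ whose positive ends have total period
at most $\Lambda$. Then $C$ meets $P_z$ for every $z\in D'$.
\end{lemma}

\begin{proof}
Otherwise there are such curves $C_n$ and points $z_n\to x$ with
$C_n\cap P_{z_n}=\emptyset$. Let $s$ be the coordinate on $\R$. By Stokes'
theorem, the integral of $d\lambda$ over $C_n\cap(\R\times W)$ is at most
$\Lambda$, and so is the integral of $ds\wedge\lambda$ over
$C_n\cap([s_1,s_1+1]\times W)$ for every $s_1$. Thus the areas are locally
bounded in $\R\times W$. By the compactness
theorem~\cite[Proposition~3.3]{taubes}, a subsequence converges there, as
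currents and locally as sets, to a $J$-holomorphic curve $C_\infty$ with
multiplicities. It passes through $(0,x)$.

The curve $C_\infty$ cannot contain $P_x$, since the integral of
$ds\wedge\lambda$ over $P_x\cap([0,1]\times W)$ is $2\Lambda$. Hence $(0,x)$
is an isolated point of $C_\infty\cap P_x$, and its local intersection number
is positive. Then $C_n$ meets $P_{z_n}$ for large $n$, which is a
contradiction.
\end{proof}

\begin{lemma}\label{lemmaclose}
Let $\mu'\in\cP$ be a finite convex combination of ergodic measures. There
are non-degenerate contact forms $\alpha_n$, with Reeb fields $R_n$, which
satisfy the following conditions.
\begin{itemize}
\item[(1)] $\alpha_n=\lambda$ on $W$, and $c_1(\alpha_n)\to c_1(\lambda)$.
\item[(2)] $R_n\to R$ uniformly on $M$, and in $C^\infty_{\rm loc}$ on an
open set $U$ which contains all periodic orbits of $R$.
\item[(3)] $\mu'$ is the limit of positive combinations $b_n$ of periodic
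orbits of $R_n$.
\end{itemize}
\end{lemma}

\begin{proof}
For each non-periodic ergodic component of $\mu'$, choose a point
$y\notin\overline W$ which is recurrent and whose forward orbit is
equidistributed for that component. Around these points take disjoint flow
boxes $[0,t_0]\times D_y$ outside $\overline W$, in which
$\lambda=dt+\lambda|_{D_y}$. Choose longer and longer orbit segments from
$y$ to points $y_n\in D_y$ with $y_n\to y$.

Join $y_n$ to $y$ by a path $p_n:[0,t_0]\to D_y$ which is constant near its
ends, has speed tending uniformly to zero, and avoids the finitely many other
points at which the chosen segments cross $D_y$. In Darboux coordinates on
$D_y$, take the affine Hamiltonian which vanishes at $p_n(t)$ and has vector
field $\dot p_n(t)$. Cut it off in a small disk about $p_n(t)$ which misses
those other points, and call the result $H_n$. Both $H_n$ and its derivative
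along $D_y$ tend uniformly to zero. Adding $H_n\,dt$ to $\lambda$ in each box
closes up the chosen segments.

The resulting forms satisfy (1) by~\eqref{eqgray}. They satisfy (2) with $U$
the complement of the arcs $[0,t_0]\times\{y\}$. They also satisfy (3),
because the periodic components of $\mu'$ are untouched for large $n$.

Every closed orbit of these forms leaves $\overline W$. So the usual
transversality argument applies to $C^\infty$-small perturbations supported
outside $\overline W$. We first make the finitely many orbits in $b_n$
non-degenerate without moving them. We then make all periodic orbits
non-degenerate, by a perturbation so small that (1), (2) and (3) persist.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propsection}]
We claim that for each $\mu\in\cP$ there is $\gamma\in\cO$ with
$\ell_\gamma(\mu)\ne0$. If every point in the support of $\mu$ is periodic,
then $\mu\in\cK$ by ergodic decomposition. In this case the cycle $\xi$ of
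Proposition~\ref{propapprox} for $\ve=1/2$ has $\ell_\xi(\mu)\ge1/2$.

Otherwise, take a non-periodic point $x$ in the support, and let $W$ and
$D'$ be as above, with $D'$ open. The open set
$W'=\phi_{(-\Lambda,\Lambda)}(D')$ has $\mu(W')>0$. Let $\mu'$, $\alpha_n$
and $b_n$ be as in Lemma~\ref{lemmaclose}. Extend $J$ from $W$ to an
$\alpha_n$-compatible structure. For large $n$, (S4) gives a curve $C_n$
through $(0,x)$ whose cycles of ends $a_n^\pm$ have total period at most
$\Lambda$. Its image is not a cylinder over a periodic orbit, since the orbit
of $x$ does not close up in time $\Lambda$. By Lemma~\ref{lemmalocal}, each
passage of a periodic orbit through $W'$ contributes at least one point to
the right-hand side of~\eqref{eqint}. Hence
\[
   \lk(a_n^+-a_n^-,b_n)\ge b_n(W')/2\Lambda .
\]
After passing to a subsequence, the orbits in $a_n^\pm$ converge to covers of
periodic orbits of $R$. In particular they stay in a compact subset of $U$.
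Let $a^\pm$ be the limit cycles. They have non-negative integer coefficients
and total period at most $\Lambda$, and Lemma~\ref{lemmaQ} gives
\[
   Q(a^+,\mu')-Q(a^-,\mu')\ge\mu'(W')/2\Lambda .
\]
Now let $\mu'$ tend to $\mu$. The cycles with non-negative integer
coefficients and total period at most $\Lambda$ form a compact set of
measures. Applying Lemma~\ref{lemmaQ} once more, we obtain two such cycles
with $\ell_{a^+-a^-}(\mu)\ge\mu(W')/2\Lambda>0$. This proves the claim.

Since $\cP$ is compact, there is a finite set $L_0\subset\cO$ such that the
functions $\ell_\gamma$, $\gamma\in L_0$, have no common zero on $\cP$.
They map $\cP$ to a compact convex set which misses the origin. So a linear
combination of them is positive on $\cP$. For $L\supset L_0$, the same
combination of the classes $[\eta_\gamma]$ satisfies the criterion of
Schwartzman and Fried on $M_L$.
\end{proof}

\section{Proofs of Theorem~\ref{thm01} and Corollary~\ref{cor02}}

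By Lemma~\ref{lemmaQ}, the function $\rho$ is bounded on $\cO\times\cO$,
diagonal included. So we can define a pseudo-metric on $\cO$ by
\[
   d(\gamma,\gamma')=\sup_{\delta\in\cO}|\rho(\delta,\gamma)-\rho(\delta,\gamma')| .
\]
We deduce Theorem~\ref{thm01} from a stronger statement, which controls the
pairings with all orbits at once.

\begin{thm}\label{thmchain}
Let $\gamma\ne\gamma'$ be periodic orbits and let $\ve>0$. There are
pairwise distinct orbits $\gamma=\gamma_0,\gamma_1,\dots,\gamma_n=\gamma'$ in
$\cO$ such that $d(\gamma_{i-1},\gamma_i)<\ve$ for $i=1,\dots,n$.
\end{thm}

\begin{proof}
We first treat homology classes. Let $L\supset L_0$ be a finite subset of
$\cO$ with at least two elements. Let $\Sigma\subset M_L$ be a cross-section
given by Proposition~\ref{propsection}, let $f$ be its return map, and let
$e\in H^1(M_L;\Z)$ be its dual class. We identify $H_1(M_L;\R)$ with $\R^L$
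by linking numbers. Each $\delta\in\cO$, whether in $L$ or not, then has a
class $h(\delta)=(\lk(\delta',\delta))_{\delta'\in L}$, and
\begin{equation}\label{eqdeg}
   0<e(h(\delta))\le C_L\,T(\delta)
\end{equation}
for a constant $C_L$. For a class $h$ with $e(h)>0$, we call $h/e(h)$ its
{\it direction}, and we write $\bar h(\delta)$ for the direction of
$h(\delta)$. A direction is called {\it realized} if it is the direction of
a closed trajectory in $M_L$. Each realized direction equals $\bar h(\delta)$
for some $\delta\in\cO$; for a trajectory on $\bd M_L$, this $\delta$ is in
$L$.

We will construct a compact connected set $\cC$ of directions which contains
$\bar h(L)$ and in which $\cC\cap\bar h(\cO)$ is dense. The surface $\Sigma$
has at least two boundary components. Assume for the moment that it is not
an annulus. By~\cite{thurston}, $f$ is isotopic to a homeomorphism $g$ with
the following structure. It preserves a union of disjoint annuli around a
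system $\Gamma$ of essential, non-peripheral curves. Its first return to each
component $P$ of the complement of these annuli is periodic or
pseudo-Anosov. We take $g$ in the standard form of~\cite{jg}, and we use the
isotopy to identify its mapping torus with $M_L$.

Let $\cC_P$ be the closure of the set of directions of the periodic orbits
of $g$ through the compact surface $P$.

\begin{claim}\label{claimpiece}
The set $\cC_P$ is compact and convex. If it is not a point, then realized
directions are dense in it.
\end{claim}

\begin{proof}
For a periodic piece, $\cC_P$ is a point. A pseudo-Anosov piece is coded, by
means of a Markov partition~\cite{flp}, by a transitive subshift of finite
type. Periodic measures are dense among the invariant measures of such a
subshift~\cite{sigmund}. Hence $\cC_P$ is the set of directions of the
asymptotic cycles of all invariant measures of the piece, which is compact
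and convex. If it is not a point, then we may discard the finitely many
periodic orbits on $\bd P$ without losing density.

An interior point of $P$ fixed by $g^q$ is a Nielsen class of $g^q$ by
itself, and its index is non-zero~\cite{jg}. So $f^q$ has a fixed point in
the corresponding class. The two closed trajectories are freely homotopic in
$M_L$, and hence they have the same direction.
\end{proof}

Let $c$ be a curve of $\Gamma$ or a component of $\bd\Sigma$. We assign a
direction to each of its two sides. To a side facing a piece $P$, we assign
the direction of a periodic orbit of $g$ on the corresponding component of
$\bd P$. This is a point of $\cC_P$. To the outer side of a component of
$\bd\Sigma$ lying over $\delta\in L$, we assign $\bar h(\delta)$. Let $\cC_c$
be the segment joining the two directions.

\begin{claim}\label{claimcurve}
If $\cC_c$ is not a point, then realized directions are dense in it.
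\end{claim}

\begin{proof}
Choose $N$ such that $g^N$ preserves all pieces and all their boundary
components, is the identity on the periodic pieces, and fixes all boundary
prongs of the other pieces. Give $\Sigma$ a hyperbolic metric with geodesic
boundary. Let $A\to\Sigma$ be the covering which corresponds to the subgroup
generated by $c$. Adding its limit points at infinity turns $A$ into a closed
annulus $\bar A$, whose interior covers the interior of $\Sigma$. The map
$f^N$ lifts to $A$ and extends to a homeomorphism $F$ of $\bar A$ isotopic to
the identity. The isotopy from $f^N$ to $g^N$ lifts as well, and its
extension is stationary on the limit points.

Fix a lift $\tilde F$ to the universal covering of $\bar A$, and let $S$ be
the generating deck transformation. There is a class $h_0$ with $e(h_0)=N$
such that each point of $A$ with a lift fixed by $S^{-p}\tilde F^q$ gives a
closed trajectory in the class $qh_0+p[c]$. Its direction is $\Psi(p/q)$,
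where $\Psi(t)=(h_0+t[c])/N$. The same formula holds for $g^N$, with the lift
determined by the isotopy.

The endpoints of $\cC_c$ are the images under $\Psi$ of the rotation numbers
of $\tilde F$ on the two boundary circles of $\bar A$. On the outer side of a
boundary component this is the definition of the asymptotic cycle. On a side
facing $P$, consider the lift of $g^N$ which has a fixed point on the
boundary line of the lifted piece. It fixes a limit point on that side other
than the ends of the line. In the pseudo-Anosov case this is the endpoint of
a boundary prong, and in the periodic case it is any other limit point of the
lifted piece. The isotopy does not move this point, so the two rotation
numbers agree.

Let $p/q$ lie strictly between the two boundary rotation numbers. Then
$S^{-p}\tilde F^q$ moves the two boundary lines in opposite directions.
By the topological Poincar\'e-Birkhoff theorem~\cite{guillou}, either it has
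a fixed point, or there is an essential simple closed curve $c'$ in $\bar A$
with $F^q(c')\cap c'=\emptyset$. In the latter case we may take $c'$ smooth
and in the interior. The pullback of $d\lambda$ is an area form there, so its
integral over the annulus between $c'$ and $F^q(c')$ is not zero.
On the other hand, $f^*\lambda-\lambda$ is the differential of the return
time on the interior of $\Sigma$. So the pullback of $\lambda$ has the same
integral over $c'$ and $F^q(c')$, which contradicts Stokes' theorem.
Hence there is a fixed point. It lies in the interior, and $\Psi(p/q)$ is
realized.
\end{proof}

Let $\cC$ be the union of the finitely many sets $\cC_P$ and $\cC_c$.
It contains $\bar h(L)$, and it is connected because $\Sigma$ is connected.
If $\cC$ is a point, then that point is in $\bar h(\cO)$. Otherwise $\cC$ is
the union of those $\cC_P$ and $\cC_c$ which are not points, and the two
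claims show that $\cC\cap\bar h(\cO)$ is dense in $\cC$.
If $\Sigma$ is an annulus, then $L$ has two elements and we let $\cC$ be the
segment between their directions. The proof of Claim~\ref{claimcurve},
applied with $\bar A=\Sigma$, gives the same conclusion.

We now choose $L$. Since $Q$ is uniformly continuous on $\cP\times\cP$, there
are $\delta_1,\dots,\delta_m\in\cO$ such that each function
$\rho(\delta,\cdot)$ on $\cO$ is uniformly within $\ve/5$ of some
$\rho(\delta_j,\cdot)$. Since $\rho$ is bounded,
Proposition~\ref{propapprox} gives a cycle $\xi$ such that
$\lk(\xi,\delta)\ge T(\delta)/2$ and
\begin{equation}\label{eqPhi}
   \left|\frac{V\lk(\delta_j,\delta)}{T(\delta_j)\lk(\xi,\delta)}
   -\rho(\delta_j,\delta)\right|<\frac\ve5
\end{equation}
for all $j$ and all $\delta\in\cO$. Let $L$ consist of $L_0$, the orbits
$\gamma,\gamma',\delta_1,\dots,\delta_m$ and the orbits in $\xi$.

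The functions $\lk(\delta_j,\cdot)$ and $\lk(\xi,\cdot)$ are then linear
functions on $H_1(M_L;\R)$. By~\eqref{eqdeg} and density, the last one is at
least $1/2C_L$ on $\cC$. So the quotients in~\eqref{eqPhi} are the values at
$\bar h(\delta)$ of continuous functions $\Phi_1,\dots,\Phi_m$ on $\cC$.
The set $\cC$ is compact and connected, and $\cC\cap\bar h(\cO)$ is dense in
it. Hence there is a finite sequence in $\cO$ from $\gamma$ to $\gamma'$,
with directions in $\cC$, along which every $\Phi_j$ changes by less than
$\ve/5$ at each step. By~\eqref{eqPhi} and the choice of the $\delta_j$,
consecutive terms are at distance less than $\ve$. Deleting the parts between
repeated terms makes the orbits pairwise distinct.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm01}]
The function $\rho(\gamma,\cdot)$ on $\cO$ is bounded and $1$-Lipschitz for
$d$. By Theorem~\ref{thmchain}, the closure $I_\gamma$ of its image is a
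compact interval. The term $\gamma_1$ of a chain starting at $\gamma$ is
different from $\gamma$, and $\rho(\gamma,\gamma_1)$ is within $\ve$ of
$\rho(\gamma,\gamma)$. So $I_\gamma$ is also the closure of the image of
$\cO\setminus\{\gamma\}$. Finally, the continuous affine function
$V\ell_\gamma/T(\gamma)$ takes the value $\rho(\gamma,\gamma')$ at
$\gamma'/T(\gamma')$, so it maps $\cK$ into $I_\gamma$. Its value at the
measure $\nu$ of Proposition~\ref{propapprox} is $1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor02}]
All the intervals $I_\gamma$ contain $1$, so their union is an interval.
The pairings of distinct orbits are dense in this union, and it contains
every $\rho(\gamma,\gamma)$. This proves (1) and (2).

If $\cO$ has two elements, then there is only one pairing of distinct orbits.
If every orbit is periodic, then the orbits have a common period by
Wadsley's theorem~\cite{wadsley}, and they are the fibers of a Seifert
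fibration. A fiber of multiplicity $a$ has $1/a$ times the period and $1/a$
times the linking numbers of a regular fiber. So all pairings are equal.

Conversely, suppose that $I(\lambda)=\{1\}$ and that $\cO$ contains three
distinct orbits $\gamma_1,\gamma_2,\gamma_3$. Then
$T(\gamma)=V\lk(\gamma,\gamma_1)/T(\gamma_1)$ for all $\gamma\ne\gamma_1$,
and
\[
   T(\gamma_1)=T(\gamma_3)\,\frac{\lk(\gamma_1,\gamma_2)}{\lk(\gamma_3,\gamma_2)} .
\]
Hence all periods are integer multiples of one positive number.
By~\cite[Theorem~1.1]{cgm}, on a closed connected $3$-manifold this implies
that every Reeb orbit is periodic.
\end{proof}

\end{document}
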